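# Complete embedded minimal surfaces of higher genus for arbitrary elliptic integrands

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that every even elliptic integrand on $\mathbb{R}^3$ admits complete embedded minimal surfaces of finite total curvature with three ends and any genus $g\geq 2$, as well as examples with any larger number of ends. The integrand need not have any further symmetry, nor be close to area.

## 1. Introduction

Surface energies that depend on the direction of the normal model the interfaces of crystals. A large part of minimal surface theory has been extended to them, from the Bernstein theorem of Jenkins [9] and the compactness theorems of White [17] to the recent min-max theories [3, 5] (see [4] for an overview). Much less is known about examples. For the area functional, Costa [2] and Hoffman–Meeks [7] found complete embedded minimal surfaces with three ends and every positive genus. Their proofs rest on the Weierstrass representation and on a large symmetry group, neither of which is available for a general energy. This leads to a basic question: does every anisotropic energy on $\mathbb{R}^3$ have complete embedded critical surfaces of positive finite genus? We prove that it does:

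**Theorem 1.1.** *Let $F$ be an elliptic integrand on $\mathbb{R}^3$. For every integer $g\geq2$ there exists a connected, properly embedded $F$-minimal surface with genus $g$, three ends and finite total curvature. More generally, for all integers $m\geq N\geq 3$ there exists such a surface with genus $(m-1)(N-2)$ and $N$ ends.*

By an *elliptic integrand* we mean a function $F\colon\mathbb{R}^3\to[0,\infty)$ which is smooth and positive away from the origin, satisfies $F(\lambda n)=|\lambda|F(n)$ for $\lambda\in\mathbb{R}$, and has $D^2F(n)$ positive definite on $n^\perp$. In particular $F$ is even. A surface $M$ with unit normal $\nu$ is *$F$-minimal* if it is critical for $\int_M F(\nu)$, that is, if $H_F:=\operatorname{tr}(D^2F(\nu)\circ d\nu)$ vanishes.

The surfaces we construct resemble $N$ parallel planes joined by small necks, and their ends are graphs of at most logarithmic growth. The necks are anisotropic catenoids, which we obtain for every $F$ by solving a linear equation on the sphere. They are placed according to the balanced configurations of Traizet [16]. We solve the equation $H_F=0$ modulo a finite-dimensional error, and identify this error with forces acting on the necks.

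The main difficulty is that there is one equation too many. Balanced configurations can be rotated, so the equation for the total torque is degenerate. For area this does no harm, because rotations preserve the energy and the torque vanishes identically. A general integrand has no such conservation law. We therefore let the direction of the planes vary along a path from $e_3$ to $-e_3$. At the end of the path the planes have returned with their sides exchanged, and the torque has changed sign. A parity argument then produces a direction in which all equations are solved. Paths that turn a surface over are a known device in min-max theory [1, 11]; here such a path enters a degree count.

Among earlier results, the closest is that of Traizet [16], who proved by means of the Weierstrass representation that nondegenerate balanced configurations give rise to minimal surfaces for area. The forces (7) and the dihedral configurations of Appendix A are his. Before that, Kapouleas [10] had constructed examples with any number of ends and high genus by desingularisation, and we follow the practice of his gluing method in solving modulo a cokernel. In the anisotropic setting, Koiso–Palmer [12] and Kuhns–Palmer [13] found catenoids and helicoidal surfaces for integrands of special form, and Inoue [8] estimated the Morse index of complete surfaces through the Gauss map. As far as we know, no complete embedded example of positive finite genus was available for a general $F$.

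Two questions are left open. We cannot prescribe the direction of the ends. Moreover, in genus one the construction yields an immersed surface, but our estimates do not decide whether it is embedded (see Remark 4.5).

## 2. Anisotropic catenoids

We write points of $\mathbb{R}^3$ as $(x,x_3)$, identify the horizontal plane with $\mathbb{C}$, and set $S(x,x_3):=(\bar x,x_3)$. For $A\in GL(3)$ one has $\int_{AM}F(\nu)=|\det A|\int_MF(A^{-T}\nu)$. Hence it suffices to prove Theorem 1.1 for one integrand of the form $F\circ L$ with $L\in GL(3)$.

**Definition 2.1.** An elliptic integrand $F$ is *normalised* if $f(\xi):=F(-\xi,1)$ satisfies $f(0)=1$, $Df(0)=0$ and $D^2f(0)=I$.

If $F$ is normalised, the graph of a function $u$ with its upward normal has $H_F=-\mathcal{Q}(u)$, where

$$\mathcal{Q}(u):=\operatorname{div}Df(\nabla u)=\Delta u+B(\nabla u):D^2u,\qquad B:=D^2f-I,\quad B(0)=0. \tag{1}$$

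Since $F$ is even, reversing the normal only changes the sign of $H_F$.

**Lemma 2.2.** *For every elliptic integrand $F$ there is a continuous path $\{F_t\}_{t\in[0,1]}$ of normalised integrands of the form $F\circ L_t$, with $L_t\in GL(3)$, such that $F_1=F_0\circ S$.*

*Proof.* Given an elliptic integrand $G$, put $P=(G(e_3)D_x^2G(e_3))^{-1/2}$ and $b=-PD_xG(e_3)/G(e_3)$. By homogeneity, $\tilde G(x,x_3):=G(Px,\,b\cdot x+x_3/G(e_3))$ is normalised. It depends continuously on $G$, and equals $G$ if $G$ is normalised. Let $F_0=\tilde F$, let $O_t$ be the rotation of angle $\pi t$ around the $x_2$-axis, and let $F_t$ be the normalisation of $F_0\circ O_t$. Since $O_1=-S$ and $F_0$ is even, $F_0\circ O_1=F_0\circ S$, which is already normalised. □

From now on $F$ ranges over the compact family of normalised integrands $(1-\theta)|\cdot|+\theta F_t$ with $\theta,t\in[0,1]$. All constants are uniform over this family.

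For a function $u$ on the sphere $\mathbb{S}^2$, let $\hat u$ be its positively $1$-homogeneous extension and $A[u]:=D^2\hat u|_{n^\perp}=\nabla^2u+u\,\mathrm{id}$. We consider the elliptic operator

$$\mathcal{L}u:=\operatorname{tr}\big(\operatorname{cof}A[F]\;A[u]\big).$$

The tensors $\operatorname{cof}A[v]$ are divergence free, so $\int u\operatorname{tr}(\operatorname{cof}A[v]\,A[w])$ is symmetric in $u,v,w$. In particular $\mathcal{L}$ is self-adjoint. The next fact goes back to Hilbert (cf. [15]).

**Lemma 2.3.** *The kernel of $\mathcal{L}$ consists of the linear functions, and $-\mathcal{L}$ has exactly one negative eigenvalue.*

*Proof.* Where $\mathcal{L}u=0$ we have $\det A[u]\leq0$, with equality only if $A[u]=0$. If $\mathcal{L}u=0$ on all of $\mathbb{S}^2$, then $2\int F\det A[u]=\int u\mathcal{L}u=0$, so $A[u]=0$ and $u$ is linear. Thus the kernel does not change as $F$ is deformed to $|\cdot|$, and neither does the number of negative eigenvalues. For $F=|\cdot|$ we have $\mathcal{L}=\Delta+2$. □

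Near $e_3$ we use the chart $n=(-\xi,1)/\sqrt{1+|\xi|^2}$ and represent $u$ by $U(\xi):=\hat u(-\xi,1)=u/n_3$. Then

$$n_3^4\,\mathcal{L}u=\operatorname{cof}D^2f(\xi):D^2U. \tag{2}$$

The antipodal map commutes with $\mathcal{L}$ and gives a chart near $-e_3$.

If $\varrho$ is a distance function, such as $|\xi|$, we write $u=O_k(\varrho^a)$ to mean that on each disc of radius $\varrho/4$, rescaled to unit size, $u$ has $C^{k,1/2}$-norm at most $C\varrho^a$. We identify $\mathbb{A}:=\mathbb{S}^2\setminus\{\pm e_3\}$ with the cylinder $\mathbb{R}\times\mathbb{S}^1$ by $n_3=\tanh s$, and set

$$\|\psi\|_{k,\beta}:=\sup_{s}\,(\cosh s)^\beta\|\psi\|_{C^{k,1/2}([s-1,s+1]\times\mathbb{S}^1)}.$$

**Lemma 2.4.** *If $\|\psi\|_{0,-3/2}\leq1$ and $\int_{\mathbb{S}^2}\psi\,n=0$, there is a unique $w\in W^{2,5/4}(\mathbb{S}^2)$ with $\mathcal{L}w=\psi$ and $\int w\,n=0$. It satisfies $\|w\|_{2,0}\leq C$, and in the chart at either pole $W=W(0)+O_2(|\xi|^{2/5})$. Higher weighted derivatives of $\psi$ control those of $W$.*

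*Proof.* We have $\psi\in L^{5/4}$, so Lemma 2.3 gives $w$. Moreover $W^{2,5/4}\subset C^{0,2/5}$. It remains to apply rescaled Schauder estimates to $W-W(0)$, using (2). □

Fix a smooth function $\Gamma$ of $n_3\in[-1,1)$, supported near $e_3$, which is represented by $\log|\xi|$ for small $\xi$. By (2),

$$\mathcal{L}\Gamma=2\pi\delta_{e_3}+\gamma,\qquad \gamma=O_k(|\xi|^{-1})\ \text{ for all }k,\qquad \int_{\mathbb{S}^2}\gamma\,n=-2\pi e_3, \tag{3}$$

where the last identity follows by testing with linear functions.

**Proposition 2.5.** *There is a proper $F$-minimal embedding $X\colon\mathbb{A}\to\mathbb{R}^3$ which has normal $n$ at $X(n)$ and satisfies $X(-n)=-X(n)$. For a sufficiently large $R$, its part over $\{|y|\geq R\}$ consists of the graphs of $\varphi(y)$ and $-\varphi(-y)$. The normal points upwards on the first graph, and*

$$\varphi(y)=-\log|y|+c+O_k(|y|^{-2/5})\quad\text{for all }k. \tag{4}$$

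*The map $X$ depends continuously on $F$ in $C^\infty_{\mathrm{loc}}$, and replacing $F$ by $F\circ S$ replaces $X$ by $S\circ X\circ S$.*

*Proof.* Let $w$ be given by Lemma 2.4 for the even function $\psi(n)=-\gamma(n)-\gamma(-n)$. Put $u(n)=\Gamma(n)+\Gamma(-n)+w(n)$ and $X=D\hat u$. Then $u$ is even, $\mathcal{L}u=0$ on $\mathbb{A}$, and $dX=A[u]$. The last sentence of the statement follows from the uniqueness of $w$.

Near $e_3$ we have $X=(-\nabla U,\,U-\xi\cdot\nabla U)$ with $U=\log|\xi|+W$. Thus $y=-\nabla U$ satisfies $-y/|y|^2=\xi+O_k(|\xi|^{7/5})$. It follows that a punctured neighbourhood of $e_3$ is mapped onto a graph over an exterior domain, and that (4) holds.

Suppose that $A[u]$ is singular at some $n_0$. Then it vanishes there, and $u_0:=u-X(n_0)\cdot n$ is a solution vanishing at $n_0$ to order at least three. It tends to $-\infty$ at both poles. By the Hartman–Wintner theorem [6], a nontrivial solution has a nodal set consisting of $2\ell$ arcs near a zero of order $\ell$. So the nodal set of $u_0$ is a finite graph whose vertices have even valency, with valency at least six at $n_0$. By Euler's formula there are at least four nodal domains, and two of them avoid the poles. The restrictions of $u_0$ to these two domains, extended by zero, span a plane on which the quadratic form of $\mathcal{L}$ vanishes. A nonzero element of this plane is orthogonal to the first eigenfunction, hence is linear by Lemma 2.3. This is impossible, as it vanishes near the poles.

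Therefore $X$ is an immersion with normal $n$. Its Gauss curvature is $K=1/\det A[u]<0$, and $H_F=\mathcal{L}u/\det A[u]=0$.

To prove injectivity we deform $F$ linearly to $|\cdot|$, for which $X$ parametrises a catenoid. Injectivity is an open condition, since the two ends are uniformly disjoint graphs. If a limit of injective maps had a double point, two sheets would touch there without crossing. They solve the same equation because $F$ is even, so they would coincide by the maximum principle. The set of double points would then be open and closed in $\mathbb{A}$, although it does not meet the ends. Hence injectivity is also a closed condition. □

We take $R$ so large that $X(\{|n_3|\leq3/4\})$ lies over $\{|y|<R-1\}$. By the *ends* of $\mathbb{A}$ we mean the two regions lying over $\{|y|\geq R\}$, and we use $y$ as a coordinate on them.

Fix a rotation-equivariant, $S$-equivariant vector field $V$ on $\mathbb{A}$ with $V\cdot n>0$ and $V=\pm e_3$ where $\pm n_3\geq3/4$. Let $\mathcal{X}$ and $\mathcal{Y}$ be the Banach spaces with norms

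$$\|v\|_{\mathcal{X}}:=\|dv\|_{1,0}+\max_{s=0}|v|,\qquad \|\psi\|_{\mathcal{Y}}:=\|\psi\|_{0,5/2}.$$

On the ends, these norms measure bounds of the form $\nabla v=O_1(|y|^{-1})$ and $\psi=O_0(|y|^{-5/2})$.

For small $v\in\mathcal{X}$, let $\mathcal{H}(v)$ be $-H_F$ for the immersion $X+vV$. Let $\sigma=1$ on the lower end and $\sigma=-1$ on the upper end. On either end,

$$X+vV\ \text{ is the graph of }\ \varphi_v:=\sigma\big(\varphi(\sigma\,\cdot)+v\big),\qquad \mathcal{H}(v)=\sigma\mathcal{Q}(\varphi_v). \tag{5}$$

To first order, the support function changes by $(V\cdot n)v$. The formula $H_F=\mathcal{L}u/\det A[u]$ therefore shows that the linearisation of $\mathcal{H}$ at $0$ is $Jv=|K|\,\mathcal{L}((V\cdot n)v)$ (compare [14] in the case of area). By (1) and (5), the remainder $\mathcal{N}(v):=\mathcal{H}(v)-Jv$ is quadratic in $v$ and decays like $|y|^{-3}$. Hence

$$\|\mathcal{N}(v)-\mathcal{N}(v')\|_{\mathcal{Y}}\leq C\big(\|v\|_{\mathcal{X}}+\|v'\|_{\mathcal{X}}\big)\|v-v'\|_{\mathcal{X}}. \tag{6}$$

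Finally, fix an even cutoff function $\zeta(n_3)\geq0$, supported in $\{|n_3|<1/2\}$, with $\int\zeta n_1^2=1$. For horizontal vectors $\lambda$ set $Z_\lambda:=|K|\,\zeta\,\lambda\cdot n$.

**Lemma 2.6.** *There are bounded linear maps $\mathcal{G}\colon\mathcal{Y}\to\mathcal{X}$ and $\Lambda\colon\mathcal{Y}\to\mathbb{R}^2$ with $J\mathcal{G}\psi=\psi+Z_{\Lambda\psi}$. On each end, $\mathcal{G}\psi$ differs from a multiple of $\log|y|$ by a bounded function.*

*Proof.* Since $|K|$ is comparable to $(\cosh s)^{-4}$, the function $\tilde\psi=\psi/|K|$ satisfies $\|\tilde\psi\|_{0,-3/2}\leq C\|\psi\|_{\mathcal{Y}}$. By (3) there are unique $\lambda=\Lambda\psi$ and $\kappa\in\mathbb{R}$ such that $\tilde\psi+\zeta\lambda\cdot n-\kappa\gamma$ is orthogonal to the linear functions. Let $w$ be the corresponding solution from Lemma 2.4, and set $\mathcal{G}\psi=(w+\kappa\Gamma)/(V\cdot n)$. □

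## 3. Gluing the necks

A *configuration* consists of distinct points $p_j\in\mathbb{C}$ and weights $\tau_j>0$, indexed by a finite set $I$ that is divided into nonempty *levels* $I_1,\dots,I_{N-1}$. We put $I_0=I_N=\emptyset$. The necks $j\in I_k$ will join the sheets $k$ and $k+1$. We write $j\sim k$ if $j\in I_{k-1}\cup I_k$, and set $\sigma_{jk}=1$ for $j\in I_k$ and $\sigma_{jk}=-1$ for $j\in I_{k-1}$. Further, let

$$r_j:=|x-p_j|,\qquad U_k:=-\sum_{j\sim k}\sigma_{jk}\tau_j\log r_j,\qquad Q_k:=\sum_{j\in I_k}\tau_j,\qquad a_k:=Q_{k-1}-Q_k .$$

Thus $U_k$ grows like $a_k\log|x|$. The *force* on $j\in I_k$ is

$$\mathcal{F}_j:=\tau_j\Big(2\sum_{l\in I_k\setminus\{j\}}\frac{\tau_l}{p_j-p_l}-\sum_{l\in I_{k-1}\cup I_{k+1}}\frac{\tau_l}{p_j-p_l}\Big). \tag{7}$$

Grouping the terms in pairs gives $\sum_j\mathcal{F}_j=0$ and

$$\sum_jp_j\mathcal{F}_j=\mathcal{W}(\tau):=\sum_k\ \sum_{j\neq l\in I_k}\tau_j\tau_l-\sum_kQ_kQ_{k+1}\in\mathbb{R}. \tag{8}$$

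**Definition 3.1.** A configuration is *admissible* if the following conditions hold.

(i) $I_1=\{0\}$ and $p_0=0$, and the weights are constant on each level.

(ii) There is a level-preserving involution $j\mapsto j^*$ with $p_{j^*}=\bar p_j$.

(iii) All forces vanish.

(iv) The kernel of the matrix $\big(p_l\,\partial_{p_l}(p_j\mathcal{F}_j)\big)_{j,l\neq0}$ consists of the constant vectors.

(v) $a_1<a_2<\dots<a_N$.

The following lemma is proved in Appendix A.

**Lemma 3.2.** *For all $m\geq N\geq3$ there is an admissible configuration with $|I_k|=m$ for $2\leq k\leq N-1$.*

Fix such a configuration $(p^0,\tau^0)$. Let $\mathcal{P}$ be the real vector space of pairs $z=(q,\delta)$, where

$$q\in\mathbb{C}^{I\setminus\{0\}},\quad \sum_j q_j=0,\qquad\qquad \delta\in\mathbb{R}^I,\quad \sum_{j\in I_k}\delta_j=0\ \text{ for }k\geq2.$$

To $z$ we associate the configuration with $p_0=0$, $p_j=p_j^0e^{q_j}$ for $j\neq0$, and $\tau_j=\tau_j^0+\delta_j$. The isometric involution $\iota(q,\delta):=((\bar q_{j^*})_j,(\delta_{j^*})_j)$ corresponds to reflecting the configuration.

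Choose $\rho>0$ smaller than a tenth of all distances $|p_j^0-p_l^0|$. Let $\mathcal{B}\subset\mathcal{P}$ be a closed ball around $0$ on which $|p_j-p_j^0|<\rho$, the weights are positive, and (v) holds. We work with the integrand $F_t$, a point $z\in\mathcal{B}$ and a small parameter $\varepsilon>0$. All estimates are uniform in $(t,z)$.

Let $v=(v_j)\in\mathcal{X}^I$ satisfy $\|v\|:=\max_j\|v_j\|_{\mathcal{X}}\leq\varepsilon^{1/4}$, and put $\varepsilon_j:=\varepsilon\tau_j$. The *neck* $\Sigma_j$ is the part of $(p_j,0)+\varepsilon_j(X+v_jV)$ lying over $\{r_j\leq2R\varepsilon_j\}$. For $j\sim k$, the end of this perturbed catenoid with sign $\sigma=\sigma_{jk}$ is the graph of

$$u_{jk}(x):=\varepsilon_j\,\varphi_{v_j}\Big(\frac{x-p_j}{\varepsilon_j}\Big),\qquad r_j\geq R\varepsilon_j. \tag{9}$$

By (4),

$$\nabla u_{jk}=\varepsilon\,O_1(r_j^{-1}). \tag{10}$$

The variation of $\nabla u_{jk}$ between $v$ and $v'$ obeys the same bound multiplied by $\|v-v'\|$.

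We define the $k$-th *sheet* by adding up the ends attached to it. Let $\eta$ be a cutoff function that vanishes on $[0,2]$ and equals $1$ on $[3,\infty)$. Put $\eta_j:=\eta(r_j/(R\varepsilon_j))$ and $b_{jk}:=\sum_{l\sim k,\,l\neq j}u_{lk}$. On $\Omega_k:=\{r_j\geq R\varepsilon_j\text{ for all }j\sim k\}$ we set

$$u_k:=\sum_{j\sim k}u_{jk}-\sum_{j\sim k}(1-\eta_j)\big(b_{jk}-b_{jk}(p_j)\big). \tag{11}$$

On the collar $\{R\varepsilon_j\leq r_j\leq2R\varepsilon_j\}$ we have $u_k=u_{jk}+b_{jk}(p_j)$. So the sheet continues the neck up to a vertical translation. These translations will be dealt with in Section 4. The error made by adding the ends is

$$E_k:=\mathcal{Q}(u_k)-\sum_{j\sim k}\Big(\prod_{l\sim k,\,l\neq j}\eta_l\Big)\mathcal{Q}(u_{jk}), \tag{12}$$

which vanishes on the collars.

**Lemma 3.3.** *Let $r:=\min_{j\sim k}r_j$. Then $E_k=\varepsilon^2\,O_0\big(r^{-2}(1+r)^{-1}\big)$. The variation of $E_k$ between $v$ and $v'$ obeys the same bound multiplied by $\|v-v'\|$.*

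*Proof.* Where all $\eta_j$ equal $1$, formula (1) gives

$$E_k=\sum_{j\sim k}\big(B(\nabla u_k)-B(\nabla u_{jk})\big):D^2u_{jk}.$$

By (10) this is bounded by $C\varepsilon^2\sum_{j\neq l}r_l^{-1}r_j^{-2}$. The claimed bound follows, since at most one of $r_j,r_l$ is less than $\rho$.

On $\{2R\varepsilon_j\leq r_j\leq3R\varepsilon_j\}$, the function $\tilde b=\eta_j(b_{jk}-b_{jk}(p_j))$ satisfies $\nabla\tilde b=O(\varepsilon)$ and $D^2\tilde b=O(1)$, while $D^2u_{jk}=O(\varepsilon^{-1})$. Hence $\mathcal{Q}(u_{jk}+\tilde b)-\mathcal{Q}(u_{jk})=O(1)$. Also $\mathcal{Q}(u_{lk})=O(\varepsilon)$ for $l\neq j$. So $E_k=O(1)$, which is the claim in this region.

All these bounds hold in the rescaled Hölder norms. Differentiating the same expressions with respect to $v$ gives the Lipschitz estimate. □

We now distribute $E_k$ among the necks. Let $\beta_j$ be translates of one radial cutoff function, centred at $p_j^0$, equal to $1$ up to radius $3\rho$ and to $0$ beyond radius $4\rho$. For $j\sim k$ put

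$$\chi_{jk}:=\beta_j+\frac{1-\sum_{l\sim k}\beta_l}{|I_{k-1}|+|I_k|}.$$

Then $\sum_{j\sim k}\chi_{jk}=1$, and $\chi_{jk}$ vanishes on $\{r_l\leq2\rho\}$ for all $l\sim k$ with $l\neq j$. Define a function $\mathcal{E}_j(v)$ on $\mathbb{A}$ by

$$\mathcal{E}_j(v)(y):=\sigma_{jk}\,\varepsilon_j\,(\chi_{jk}E_k)(p_j+\varepsilon_jy)$$

on the end attached to the sheet $k$, and by zero away from the ends. On the support of $\chi_{jk}$ we have $r_j\leq Cr$. Lemma 3.3 thus bounds $\mathcal{E}_j(v)$ by $C\varepsilon|y|^{-2}(1+\varepsilon|y|)^{-1}\leq C\varepsilon^{1/2}|y|^{-5/2}$, and we obtain

$$\|\mathcal{E}_j(v)\|_{\mathcal{Y}}\leq C\varepsilon^{1/2},\qquad \|\mathcal{E}_j(v)-\mathcal{E}_j(v')\|_{\mathcal{Y}}\leq C\varepsilon^{1/2}\|v-v'\|. \tag{13}$$

**Proposition 3.4.** *For small $\varepsilon$ and all $(t,z)\in[0,1]\times\mathcal{B}$, the system*

$$v_j=-\mathcal{G}\big(\mathcal{N}(v_j)+\mathcal{E}_j(v)\big),\qquad j\in I, \tag{14}$$

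*has a unique solution $v=v(t,z)$ with $\|v\|\leq\varepsilon^{1/4}$. It has the following properties.*

(i) *$\mathcal{Q}(u_k)=0$ on $\Omega_k$, and $H_F=-Z_{\lambda_j}/\varepsilon_j$ on $\Sigma_j$ for some $\lambda_j\in\mathbb{R}^2$.*

(ii) *$v$ depends continuously on $(t,z)$ in $C^2_{\mathrm{loc}}(\mathbb{A})$.*

(iii) *$v_j(1,\iota z)=v_{j^*}(0,z)\circ S$.*

*Proof.* By (6) and (13), the right-hand side of (14) has norm at most $C\varepsilon^{1/2}$ and Lipschitz constant at most $C\varepsilon^{1/4}$ on the given ball. So it has a unique fixed point.

By Lemma 2.6, $\mathcal{H}(v_j)+\mathcal{E}_j(v)=Z_{\lambda_j}$ for some $\lambda_j$. As $\mathcal{E}_j(v)$ vanishes on the neck, this gives the claim on $\Sigma_j$. As $Z_{\lambda_j}$ vanishes on the ends, (5) gives $\mathcal{Q}(u_{jk})=-\chi_{jk}E_k$. The product in (12) equals $1$ on the support of $\chi_{jk}$. Therefore $\mathcal{Q}(u_k)=E_k-\sum_j\chi_{jk}E_k=0$, which proves (i).

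Let $(t_i,z_i)\to(t,z)$. A subsequence of the solutions converges in $C^2_{\mathrm{loc}}$ to some $v$ with $\|v\|\leq\varepsilon^{1/4}$. The arguments of $\mathcal{G}$ in (14) converge pointwise and are bounded in $\mathcal{Y}$. After division by $|K|$ they converge in $L^{5/4}(\mathbb{S}^2)$, by dominated convergence. The construction of $\mathcal{G}$ then shows that $v$ solves (14) at $(t,z)$, and (ii) follows from uniqueness.

Finally, $F_1=F_0\circ S$ and every step of the construction commutes with $S$. So (iii) also follows from uniqueness. □

## 4. Closing the surface

Let $v$ be given by Proposition 3.4. Two obstructions remain: the vectors $\lambda_j$, and the vertical translations needed to assemble the pieces. We begin with the latter. For $j\in I_k$ put

$$d_j:=b_{jk}(p_j)-b_{j,k+1}(p_j).$$

Suppose that $d_j$ depends only on the level of $j$. Choose numbers $h_k$ with $h_{k+1}-h_k=d_j$ for $j\in I_k$. Then the graphs of $u_k+h_k$ and the necks $\Sigma_j$, raised by $h_k+b_{jk}(p_j)$, agree on the collars. They form an immersed surface, which we denote by $M$.

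**Lemma 4.1.** *For $j\in I_k$ we have $d_j=\varepsilon|\log\varepsilon|\,(2\tau_j+a_k-a_{k+1})+O(\varepsilon)$.*

*Proof.* On the ends, $|v_l|\leq C\varepsilon^{1/4}(1+\log|y|)$. Hence (4) and (9) give

$$u_{lk}=-\sigma_{lk}\,\varepsilon\tau_l\log(r_l/\varepsilon)+O\big(\varepsilon+\varepsilon^{5/4}\log(2+|x|)\big). \tag{15}$$

Up to errors $O(\varepsilon)$, it follows that $b_{jk}(p_j)=\varepsilon|\log\varepsilon|(a_k+\tau_j)$ and $b_{j,k+1}(p_j)=\varepsilon|\log\varepsilon|(a_{k+1}-\tau_j)$. □

Let $\Phi_j\in\mathbb{C}$ be the horizontal part of $\int_{\Sigma_j}H_F\,\nu$.

**Lemma 4.2.** *For small $\varepsilon$, the vector $\Phi_j$ vanishes if and only if $\lambda_j$ does. Moreover $\sum_j\Phi_j=0$, and $\varepsilon^{-2}\Phi_j\to2\pi\overline{\mathcal{F}_j}$ as $\varepsilon\to0$, uniformly in $(t,z)$.*

*Proof.* The measure $|K|\,dA$ on the catenoid is the area measure of the sphere. So Proposition 3.4 (i) gives $\Phi_j=-\varepsilon_j\big(\lambda_j+O(\varepsilon^{1/4}|\lambda_j|)\big)$, which proves the first claim.

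On any immersed surface $Y$, the form $DF(\nu)\times dY$ has differential $H_F\,\nu\,dA$. On a graph, the horizontal part of its integral over a horizontal circle is $\oint T(\nabla u)\,\partial_r\,ds$, where

$$T(\xi):=\xi\otimes Df(\xi)-f(\xi)I=-I+\xi\otimes\xi-\tfrac12|\xi|^2I+O(|\xi|^3).$$

This does not depend on the orientation of the graph, because $F$ is even. Since the sheets are $F$-minimal, Stokes' theorem gives

$$\Phi_j=\sum_{k:\,j\sim k}\ \oint_{r_j=\rho}T(\nabla u_k)\,\partial_r\,ds. \tag{16}$$

For fixed $k$, the sum of these integrals over $j\sim k$ equals the integral over an arbitrarily large circle. That integral tends to zero, because $T(\nabla u_k)=-I+O(|x|^{-2})$. Hence $\sum_j\Phi_j=0$.

By (4), $\varepsilon^{-1}\nabla u_k\to\nabla U_k$ uniformly on the circles in (16). If $U=\alpha\log r_j+h$ with $h$ harmonic in the disc, the mean value property gives

$$\oint\big(\nabla U\otimes\nabla U-\tfrac12|\nabla U|^2I\big)\partial_r\,ds=2\pi\alpha\nabla h(p_j).$$

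We apply this to the two sheets attached to $j$. Since $\nabla\log|x|=1/\bar x$, the sum is $2\pi\overline{\mathcal{F}_j}$. □

**Proposition 4.3.** *For every small $\varepsilon$ there is $(t,z)\in[0,1]\times\mathcal{B}$ at which all $\lambda_j$ vanish and $d_j$ depends only on the level of $j$.*

*Proof.* For $j\neq0$ let $\mu_j:=p_j\overline{\Phi_j}/(2\pi\varepsilon^2)$. Define $\Psi^\varepsilon=(q',\delta')\colon[0,1]\times\mathcal{B}\to\mathcal{P}$ as follows:

- $q'_j$ is $\mu_j$ minus the mean of the $\mu_l$;
- $\delta'_0=\operatorname{Re}\sum_{l}\mu_l$;
- for $j\neq0$, $\delta'_j$ is $d_j/(2\varepsilon|\log\varepsilon|)$ minus the mean of this quantity over the level of $j$.

Define also the torque $\Theta^\varepsilon:=\operatorname{Im}\sum_l\mu_l$. At a common zero of $\Psi^\varepsilon$ and $\Theta^\varepsilon$, the numbers $d_j$ are constant on each level and $\Phi_j=0$ for $j\neq0$. By Lemma 4.2, also $\Phi_0=0$, and all $\lambda_j$ vanish. So it suffices to find a common zero.

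Both maps are continuous by Proposition 3.4 (ii). By part (iii) of the same proposition, $\mu_j(1,\iota z)=\overline{\mu_{j^*}(0,z)}$ and $d_j(1,\iota z)=d_{j^*}(0,z)$. Therefore

$$\Psi^\varepsilon(1,\iota z)=\iota\Psi^\varepsilon(0,z),\qquad\Theta^\varepsilon(1,\iota z)=-\Theta^\varepsilon(0,z). \tag{17}$$

By (8) and Lemmata 4.1 and 4.2, $\Psi^\varepsilon$ converges uniformly as $\varepsilon\to0$ to the map $\Psi^0(z)$ with components

$$q'_j=p_j\mathcal{F}_j-\frac{\mathcal{W}(\tau)}{|I|-1},\qquad\delta_0'=\mathcal{W}(\tau),\qquad\delta_j'=\delta_j\quad(j\neq0).$$

We have $\Psi^0(0)=0$, and we claim that $D\Psi^0(0)$ is invertible. An element $(q,\delta)$ of its kernel has $\delta_j=0$ for $j\neq0$. Then $\delta_0=0$, because $\partial\mathcal{W}/\partial\tau_0=-Q_2\neq0$. Finally $q=0$, by Definition 3.1 (iv) and $\sum q_j=0$.

We may thus assume that $\mathcal{B}$ was chosen so small that $\Psi^0$ has no zero on $\partial\mathcal{B}$ and has degree $\pm1$. For small $\varepsilon$, the same holds for every $\Psi^\varepsilon(t,\cdot)$. In view of (17), Lemma B.1 provides the common zero. □

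**Lemma 4.4.** *For small $\varepsilon$, the surface $M$ corresponding to the parameters of Proposition 4.3 is embedded.*

*Proof.* Let $w_k:=u_{k+1}+h_{k+1}-u_k-h_k$ on $\Omega_k\cap\Omega_{k+1}$. By (11), (15) and Lemma 4.1, for any $j\in I_k$,

$$\varepsilon^{-1}w_k=2\tau_j|\log\varepsilon|+U_{k+1}-U_k+O\big(1+\varepsilon^{1/4}\log(2+|x|)\big). \tag{18}$$

Here

$$U_{k+1}-U_k=2\sum_{l\in I_k}\tau_l\log r_l-\sum_{l\in I_{k-1}\cup I_{k+1}}\tau_l\log r_l.$$

Outside the discs $\{r_j\leq\rho\}$ with $j\in I_k$, this is at least $(a_{k+1}-a_k)\log(2+|x|)-C$. By condition (v), we get $w_k\geq c\,\varepsilon|\log\varepsilon|$ there, for some $c>0$.

Inside such a disc, (18) reads $\varepsilon^{-1}w_k=2\tau_j\log(r_j/\varepsilon)+O(1)$. This is positive for $r_j\geq R_1\varepsilon_j$, where $R_1\geq3R$ is a fixed constant. So the sheets are strictly ordered outside the disjoint discs $D_j:=\{r_j\leq R_1\varepsilon_j\}$.

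Now let $j\in I_k$. Over $D_j$, the neck and the sheets $k$ and $k+1$ form an annulus. After translation and rescaling by $1/\varepsilon_j$, its $C^1$-distance from a fixed compact part of the catenoid tends to zero. Hence the annulus is embedded, by Proposition 2.5, and has height $O(\varepsilon)$. The other sheets are ordered graphs over all of $D_j$, with oscillation $O(\varepsilon^2)$. Along $\partial D_j$ they are at distance at least $c\,\varepsilon|\log\varepsilon|$ from the annulus, so they do not meet it. □

*Proof of Theorem 1.1.* Given $m\geq N\geq3$, we use the configuration of Lemma 3.2 and a small $\varepsilon$. By Propositions 3.4 and 4.3 and Lemma 4.4, $M$ is an embedded $F_t$-minimal surface for some $t$. It is smooth by elliptic regularity.

Outside a compact set, $M$ consists of $N$ graphs over an exterior domain, so it is proper. These graphs have at most logarithmic growth by Lemma 2.6. They satisfy $|D^2u_k|\leq C|x|^{-2}$ by (10), so the total curvature is finite. Topologically, $M$ consists of $N$ planes joined into a connected surface by $1+m(N-2)$ tubes. Its genus is therefore

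$$1+m(N-2)-(N-1)=(m-1)(N-2).$$

Since $F_t=F\circ L_t$, the image of $M$ under $L_t^{-T}$ is $F$-minimal and has the same properties. The case $N=3$, $m=g+1$ is the first assertion. □

*Remark* 4.5. For $N=3$ and $m=2$, the configuration of Appendix A satisfies (i)–(iv) of Definition 3.1, but $a_1=a_2$. Condition (v) was only used in Lemma 4.4, so we still obtain an immersed $F$-minimal torus with three embedded ends. Whether its two lower ends intersect depends on terms beyond the precision of (18).

## A. Admissible configurations

The configurations below are the dihedral ones of [16]. We verify the properties that we need.

*Proof of Lemma 3.2.* Let $\omega=e^{2\pi i/m}$. The first level is the origin, with weight $Q_1$. For $2\leq k\leq N-1$, the level $k$ consists of the $m$ points $\rho_k\omega^l$, each with weight $Q_k/m$, where $\rho_k\in\mathbb{C}\setminus\{0\}$ and $\rho_{N-1}=1$. Put $x_2=1$ and

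$$\vartheta_k=\rho_{k-1}/\rho_k,\qquad x_k=\frac{1}{1-\vartheta_k^m}\qquad(3\leq k\leq N-1).$$

We use the identities $\sum_l p/(p-\rho_k\omega^l)=mp^m/(p^m-\rho_k^m)$ and $2\sum_{l=1}^{m-1}(1-\omega^l)^{-1}=m-1$. They show that the forces vanish if and only if

$$\big(1-\tfrac1m\big)Q_k=Q_{k-1}x_k+Q_{k+1}(1-x_{k+1}),\qquad2\leq k\leq N-1, \tag{19}$$

where the last term is absent for $k=N-1$. Condition (v) says that the sequence $Q_0,\dots,Q_N$, with $Q_0=Q_N=0$, is strictly concave. Condition (ii) holds if the $x_k$ are real.

We first find a strictly concave solution of (19). Let

$$Y_k:=\sum_{l=k}^{N-1}\Big(\big(1-\tfrac1m\big)Q_l^2-Q_lQ_{l+1}\Big),\qquad\text{so that}\quad\mathcal{W}=Y_2-Q_1Q_2 .$$

Consider the two concave sequences given by $Q_k=N-k$ and by $Q_k=k$ for $1\leq k\leq N-1$. For the first, $\mathcal{W}<0$. For the second, $\mathcal{W}=\sum_{k=2}^{N-1}(k-k^2/m)>0$, because $m\geq N$. After adding a small multiple of $k(N-k)$ to both and interpolating, we obtain a strictly concave sequence with $\mathcal{W}=0$. We perturb $Q_2,\dots,Q_{N-1}$, keeping $Q_1=Y_2/Q_2$, so that no $Y_k$ vanishes. Then the nonzero numbers $x_k=Y_k/(Q_{k-1}Q_k)$ solve (19), and $x_2=1$.

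Conversely, if we normalise $Q_{N-1}=1$, then (19) determines $Q_{N-2},\dots,Q_1$ as rational functions of the nonzero numbers $x_3,\dots,x_{N-1}$. Hence strict concavity holds on a nonempty open set of real $(x_3,\dots,x_{N-1})$. A generic point of this set has $x_k\neq1$ for $k\geq3$ and distinct radii $|\rho_k|$, so it defines a configuration.

It remains to check (iv). The matrix in question acts by

$$(\mathcal{D}q)_j=\sum_{l\neq0,j}\kappa_{jl}(q_j-q_l),\qquad\kappa_{jl}=-c_{jl}\,\frac{\tau_j\tau_l\,p_jp_l}{(p_j-p_l)^2}.$$

Here $c_{jl}=2$ on the same level, $c_{jl}=-1$ on adjacent levels, and $c_{jl}=0$ otherwise. Since $\mathcal{D}$ commutes with the cyclic symmetry, it preserves both the vectors that are constant on each level and the vectors with zero sum on each level.

On the first subspace, $\mathcal{D}$ is the weighted Laplacian of a path. The weight between the levels $k-1$ and $k$ is $Q_{k-1}Q_k\vartheta_k^m/(1-\vartheta_k^m)^2\neq0$. So the kernel consists of the constants.

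On the second subspace, $\det\mathcal{D}$ is a rational function of $\vartheta=(\vartheta_3,\dots,\vartheta_{N-1})$. At $\vartheta=0$, equation (19) gives $Q_{k-1}=(1-1/m)Q_k>0$. There the coefficients $\kappa_{jl}$ between different levels vanish, and those within a level are positive. So the determinant is nonzero at $\vartheta=0$, which settles the case $N=3$. For $N>3$, our parameters $\vartheta$ fill an open subset of a product of real lines in $\mathbb{C}^{N-3}$, on which a nonzero rational function cannot vanish identically. A generic choice therefore satisfies (iv). □

## B. A parity lemma

**Lemma B.1.** *Let $\iota$ be a linear isometric involution of a Euclidean space $\mathcal{P}$, and let $\mathcal{B}$ be a closed ball around $0$. Let $\Psi\colon[0,1]\times\mathcal{B}\to\mathcal{P}$ and $\Theta\colon[0,1]\times\mathcal{B}\to\mathbb{R}$ be continuous, with*

$$\Psi(1,\iota z)=\iota\Psi(0,z),\qquad\Theta(1,\iota z)=-\Theta(0,z).$$

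*Assume that $\Psi$ has no zero on $[0,1]\times\partial\mathcal{B}$ and that $\deg(\Psi(0,\cdot),\mathcal{B},0)$ is odd. Then $\Psi$ and $\Theta$ have a common zero.*

*Proof.* Suppose not, and let $\mathcal{U}_t^\pm:=\{z\in\operatorname{int}\mathcal{B}:\pm\Theta(t,z)>0\}$. Then $\Psi$ has no zero on the relative boundary of the open sets $\bigcup_t\{t\}\times\mathcal{U}_t^\pm$. By the homotopy invariance of the Brouwer degree for varying domains, $d^\pm:=\deg(\Psi(t,\cdot),\mathcal{U}_t^\pm,0)$ does not depend on $t$. By additivity, $d^++d^-$ is odd.

On the other hand, $\mathcal{U}_1^+=\iota\,\mathcal{U}_0^-$ and $\Psi(1,\cdot)=\iota\circ\Psi(0,\cdot)\circ\iota$. Conjugation by $\iota$ preserves the degree, so $d^+=d^-$. This is a contradiction. □
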